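\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\sign}{\operatorname{sign}}
\begin{document}

\title{Exact controllability of the Allen--Cahn equation, uniformly in the sharp interface limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Allen--Cahn equation with a control supported in a fixed open set, as the width $\eps$ of the interface goes to zero. Near any smooth mean curvature flow whose components all meet the control region at some common time, we prove exact controllability to trajectories with bounded action, for a set of initial interfaces that does not depend on $\eps$. Earlier estimates gave a cost exponentially large in a power of $1/\eps$. A Carleman inequality conjugated by the profile of the layer bounds the observability constant of the linearized equation uniformly. This constant is exponentially large if a component of the interface avoids the control region.
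\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{Controlled Allen--Cahn problem}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, for instance a flat torus. Let $\omega\subset M$ be open and $T>0$. A medium with two phases $\pm1$, separated by a layer of width $\eps$, is described by
\[
(S_f)\quad\left\{\begin{array}{ll}
u_t-\Delta u+\eps^{-2}W'(u)=f1_\omega&\text{in }(0,T)\times M,\\
u(0,\cdot)=u_0&\text{in }M,
\end{array}\right.
\qquad W(u)=\tfrac14(1-u^2)^2.
\]
Across the layer, the solution follows the profile $q(\zeta)=\tanh(\zeta/\sqrt2)$. When $f=0$ and $\eps\to0$, the layer moves by mean curvature \cite{Ch1,dMS,AHM}. The natural size of a force is its \emph{action} $\eps\|f\|^2_{L^2}$, which is of order one when the force changes the velocity of the layer by an amount of order one \cite{KORV,MR}.

We study \emph{exact controllability to trajectories}:
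\[
\text{given $u_0$ and a solution $\bar u$ of $(S_0)$, find $f$ such that $u(T)=\bar u(T)$.}
\]
For fixed $\eps$ this is locally possible \cite{FI}; see also \cite{CT,RZ,XXZ}. The argument rests on an observability inequality for the adjoint system
\[
(S')\qquad -\varphi_t-\Delta\varphi+V\varphi=0,\qquad V=\eps^{-2}W''(\bar u).
\]
The general bound for its constant is $\exp(C(1+1/T+T\|V\|_\infty+\|V\|_\infty^{2/3}))$ \cite{FZ}. The spectral estimates of \cite{dMS,Ch2} remove the term $T\|V\|_\infty$, which leaves $\exp(C\eps^{-4/3})$. The exponent $2/3$ is optimal for general complex potentials \cite{DZZ}, and the refinement for Lipschitz potentials in \cite{ZZ} is again exponential here. The resulting local theorem covers only exponentially small perturbations of $\bar u$.

Whether controllability survives the limit $\eps\to0$ has, to our knowledge, remained open. The analogous question for vanishing viscosity goes back to \cite{CG}. For interfaces, the closest works that we know are the following. The papers \cite{KORV,MR} study the limit of the action when the force may act everywhere. In \cite{BCS}, controlled motions of sets are approximated by controlled reaction-diffusion fronts, in another scaling and without a prescribed final state. Optimal control of $(S_f)$ is analyzed in \cite{CP}, with attention to the dependence on $\eps$. A sharp interface model, the Stefan problem with surface tension, is controlled in \cite{GM}.

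\paragraph{Main results}

An \emph{interface} is a nonempty closed embedded hypersurface which is the common boundary of two open sets, the phases, that partition its complement. We write $d$ for its signed distance. A \emph{flow} is a family $(\Sigma_t)_{0\le t\le T}$ of interfaces which moves, together with its phases, by a parametrization of class $C^4$ in time and space. Its forcing and its action are
\[
\beta=(d_t-\Delta d)|_{\Sigma_t},\qquad \mathcal A(\Sigma)=\int_0^T\!\!\int_{\Sigma_t}\beta^2.
\]
Mean curvature flow corresponds to $\beta=0$. For $K\ge1$, our initial data will belong to
\[
X_\eps(\Sigma_0,K)=\{u_0\in L^\infty(M):\ |u_0|\le1,\ \ \pm u_0\ge\tfrac12\text{ wherever }\pm d\ge K\eps\}.
\]
Throughout the paper, $(\Gamma_t)_{0\le t\le T}$ is a smooth mean curvature flow, and $\bar u$ is the solution of $(S_0)$ with any initial datum $\bar u_0\in X_\eps(\Gamma_0,K)$. Our geometric condition is
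\[
(G)\qquad\text{there is $t_*\in(0,T)$ such that $\omega$ meets every component of $\Gamma_{t_*}$.}
\]
A flow $(\Sigma_t)$ is called \emph{admissible} if its forcing vanishes outside a compact subset of $\omega$ and if $\Sigma_t=\Gamma_t$, with the same phases, for $t\ge t_*$.

\begin{theorem}\label{main}
Assume $(G)$.
\begin{itemize}
\item Let $(\Sigma_t)$ be admissible and $K\ge1$. There is $\eps_0>0$ with the following property. For $\eps<\eps_0$, $u_0\in X_\eps(\Sigma_0,K)$ and $\bar u_0\in X_\eps(\Gamma_0,K)$, there is $f\in L^2((0,T)\times\omega)$ such that the solution of $(S_f)$ satisfies $u(T)=\bar u(T)$. Moreover, uniformly with respect to $u_0$ and $\bar u_0$,
\[
\eps\|f\|^2_{L^2((0,T)\times\omega)}\longrightarrow\frac{2\sqrt2}{3}\,\mathcal A(\Sigma)\qquad\text{as }\eps\to0.
\]
\item There are $\delta,C>0$ such that, for every smooth $h_0$ with $\|h_0\|_{C^3(\Gamma_0)}\le\delta$, the normal graph of $h_0$ over $\Gamma_0$ is the initial state of an admissible flow with $\mathcal A(\Sigma)\le C\|h_0\|_{C^3}^2$.
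\end{itemize}
\end{theorem}

Thus a whole neighbourhood of $\Gamma_0$, independent of $\eps$, can be steered exactly onto the target with bounded action.

\begin{remark}
The first item needs neither smallness nor stability of the flow. Reaching $\bar u(T)$ exactly costs asymptotically no more than moving the sharp interface. The data need no regularity and no energy bound. Smooth data independent of $\eps$ are treated in Appendix~A.
\end{remark}

For $t_0\in(0,T)$, let $C_{obs}(\eps)$ be the best constant in
\[
\|\varphi(t_0)\|_{L^2(M)}\le C_{obs}(\eps)\,\|\varphi\|_{L^2((t_0,T)\times\omega)}
\]
over all solutions of $(S')$ with $\varphi(T)\in L^2(M)$. By duality, it is the cost of null controls for the linearized equation.

\begin{theorem}\label{lin}
The following holds for small $\eps$, with $c,C>0$ independent of $\eps$ and of $\bar u_0\in X_\eps(\Gamma_0,K)$.
\begin{itemize}
\item If $(G)$ holds with $t_*>t_0$, then $C_{obs}(\eps)\le C$.
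\item If one component of $\Gamma_t$ avoids $\overline\omega$ for all $t\in[t_0,T]$, then $C_{obs}(\eps)\ge e^{c/\eps}$.
\end{itemize}
\end{theorem}

\begin{remark}
For a connected interface, this covers every situation except that of a flow which touches $\partial\omega$ without entering $\omega$.
\end{remark}

Section 1 describes the solutions up to any power of $\eps$. It uses the barriers of \cite{FM,Ch1}, expansions of the kind introduced in \cite{dMS}, and the blow-up argument of \cite{AM}. Section 2 contains a Carleman inequality of the type of \cite{FI}, for a measure that may degenerate at an arbitrary rate transversally to the gradient of the Carleman weight. In Section 3 we take the squared profile of the layer as this measure and prove both theorems.

\medskip
\noindent\textbf{Notations:}
Constants do not depend on $\eps$ or on the data in $X_\eps$, and $\eps$ is always small. We write $O(\eps^\infty)$ for a quantity which is $O(\eps^k)$ for every $k$. Given a small $r>0$, $\chi$ is a smooth even function with values in $[0,1]$, equal to $1$ on $[-r/2,r/2]$ and supported in $(-r,r)$. We often use
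\[
q''=W'(q),\qquad W''(q)=2-3\sqrt2\,q',\qquad |q''|+|q'''|\le Cq'\le Ce^{-\sqrt2|\zeta|}.
\]

\section{Basic properties of diffuse interfaces}

\subsection{Thickness of the layer}

There is $\Lambda>0$ such that
\begin{equation}\label{FM}
\Lambda q'+\frac{W'(q+\sigma)-W'(q)}{\sigma}\ge\frac14\qquad\text{for }\zeta\in[-\infty,\infty],\quad 0<|\sigma|\le\tfrac34.
\end{equation}
Indeed, at $q=\pm1$ the quotient equals $(1\pm\sigma)(2\pm\sigma)\ge5/16$, while $q'$ is bounded from below on compact sets. Let $\N(u)=Pu+\eps^{-2}W'(u)$, where $P$ is a linear parabolic operator without term of order zero.

\begin{lemma}\label{barrier}
Let $(v_s)_{|s|\le S}$ be a family of functions of $(t,x)$. Assume that \eqref{FM} holds with $v_s$, $\partial_sv_s$, $1/8$ in place of $q$, $q'$, $1/4$, and that $|\N(v_s)-f|\le\rho(t)+\mu(t)|s|$, where $\rho,\mu\ge0$. Let $s,\sigma\ge0$ solve
\[
s'=\Lambda\eps^{-2}\sigma,\qquad\sigma'=-\tfrac18\eps^{-2}\sigma+\rho+\mu s.
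\]
As long as $s\le S$ and $\sigma\le3/4$, the functions $v_{s(t)}+\sigma(t)$ and $v_{-s(t)}-\sigma(t)$ are a supersolution and a subsolution of $\N(u)=f$. Moreover,
\begin{equation}\label{gron}
(s+8\Lambda\sigma)(t)\le e^{8\Lambda\int_{t_0}^t\mu}\Big((s+8\Lambda\sigma)(t_0)+8\Lambda\int_{t_0}^t\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\N(v_{s(t)}+\sigma)-f\ge-\rho-\mu s+\sigma'+\frac18\eps^{-2}\sigma=0$, and symmetrically for the subsolution. Gronwall's lemma applies to $(s+8\Lambda\sigma)'=8\Lambda(\rho+\mu s)$.
\end{proof}

\begin{lemma}\label{layer}
Let $(\Sigma_t)$ be a flow and $Y$ a $C^1$ vector field such that $d_t-\Delta d-Y\cdot\nabla d=O(|d|)$ near $\Sigma_t$. Let $u$ solve
\[
u_t-\Delta u-Y\cdot\nabla u+\eps^{-2}W'(u)=0,\qquad u(0)\in X_\eps(\Sigma_0,K).
\]
Then $|u|\le1$ and, with $\sigma_\eps(t)=e^{-t/(8\eps^2)}+C\eps^2$,
\begin{equation}\label{trap}
q(d/\eps-C)-\sigma_\eps\le u\le q(d/\eps+C)+\sigma_\eps.
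\end{equation}
Fix $t\in(0,T)$, and take any sequences of data and of points of $\Sigma_t$, with $\eps\to0$. Along a subsequence, the rescalings of $u(t)$ at scale $\eps$ around these points converge in $C^1_{loc}(\R^n)$ to a translate of $q(x_n)$, where $x_n$ is the normal direction.
\end{lemma}

\begin{proof}
The maximum principle gives $|u|\le1$. Set $v_s=\chi(d)q(d/\eps+s)+(1-\chi(d))\sign d$. For $s$ in a bounded set,
\[
|\N(v_s)|\le C\eps^{-1}|d|\,q'(d/\eps+s)+O(\eps^\infty)\le C(1+|s|),
\]
and the last constant does not depend on this set when $\eps$ is small. Apply Lemma~\ref{barrier} with $s(0)=K+1$ and $\sigma(0)=2/3$. The two barriers enclose $u(0)$. By \eqref{gron}, $s$ is bounded, so $\sigma\le\frac23e^{-t/(8\eps^2)}+C\eps^2$. This proves \eqref{trap}.

By parabolic estimates, the space-time rescalings converge along a subsequence to a solution of $v_t=\Delta v-W'(v)$ on $\R\times\R^n$ lying between two translates of $q(x_n)$. Such a solution is itself a translate of $q(x_n)$, by \cite[Theorem 3.1]{BH}.
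\end{proof}

\subsection{Approximate solutions}

Put $\Gamma=\Gamma_0$. By isotopy extension, there is a smooth family of diffeomorphisms $\Psi_t$ of $M$ sending the normal coordinates $(y,z)\in\Gamma\times[-4r,4r]$ around $\Gamma$ to normal coordinates around $\Gamma_t$. We pull everything back by $\Psi_t$. The interface is now fixed, the metric depends on time, and $\partial_t-\Delta$ becomes $P=\partial_t+X\cdot\nabla-\Delta$. In the tube, the metric is the sum of $dz^2$ and of a metric $\langle\cdot,\cdot\rangle_z$ on $\Gamma$, and
\[
P=P_z-\partial_z^2+b\,\partial_z,\qquad b=Pz=\kappa(t,y)z+O(z^2).
\]
Here $P_z$ is a parabolic operator in $(t,y)$ without term of order zero, and $b$ vanishes at $z=0$ because the flow is by mean curvature. We extend these coefficients from $|z|\le r$ to $z\in\R$ with bounded derivatives, and we set
\[
J=P_0-\kappa,\qquad H=-\partial_\zeta^2+W''(q).
\]

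Let $\mathcal S$ be the space of smooth functions of $(t,y,\zeta)$ whose derivatives all decay faster than any power of $|\zeta|$. We use two classical facts (see \cite{dMS} and \cite[Section 5.4]{He}). First, $Hq'=0$, and $H$ is an isomorphism of the subspace of $\mathcal S$ orthogonal to $q'$ in $L^2(d\zeta)$. Second, if $\Pi$ is the projection on $q'$, then $e^{-tH}(1-\Pi)$ has norm at most $Ce^{-ct}$ on bounded uniformly continuous functions.

The functions $\zeta q'$ and $q''$ are odd, so we can solve $H\Theta_1=-\zeta q'$ and $H\Theta_2=q''$. Given $a(t,y)$ and $w\in\mathcal S$, define
\begin{gather*}
\tilde w=\kappa\Theta_1+|\nabla a|_0^2\,\Theta_2+w,\qquad U=q+\eps^2\tilde w,\\
u[a,w]=\chi(z)\,U(t,y,z/\eps+a)+(1-\chi(z))\sign z,
\end{gather*}
where $\sign z$ denotes the phase outside the tube. Suppose that $a$ is bounded, that $w$ is bounded in $\mathcal S$, and that the derivatives of $a$ grow at most polynomially in $1/\eps$. The chain rule gives
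\[
\N(u[a,w])=\chi\,E(a,w)(t,y,z/\eps+a)+O(\eps^\infty),
\]
where $E(a,w)$ is the following function of $(t,y,\zeta)$, the coefficients being taken at $z=\eps(\zeta-a)$:
\begin{equation}\label{E}
E=\frac{W'(U)-U_{\zeta\zeta}}{\eps^2}+P_zU+\Big(P_za+\frac b\eps\Big)U_\zeta-2\langle\nabla a,\nabla U_\zeta\rangle_z-|\nabla a|_z^2U_{\zeta\zeta}.
\end{equation}
By the choice of $\Theta_1$ and $\Theta_2$,
\begin{equation}\label{split}
E(a,w)=(Ja)\,q'+Hw+R(a,w),
\end{equation}
with
\begin{align*}
R={}&3\eps^2q\tilde w^2+\eps^4\tilde w^3+\big((P_z-P_0)a+\eps^{-1}(b-\kappa z)\big)q'-(|\nabla a|_z^2-|\nabla a|_0^2)q''\\
&+\eps^2\big(P_z\tilde w+(P_za+\eps^{-1}b)\tilde w_\zeta-2\langle\nabla a,\nabla\tilde w_\zeta\rangle_z-|\nabla a|_z^2\tilde w_{\zeta\zeta}\big).
\end{align*}

A \emph{bounded pair} is a family $(a,w)$, indexed by $\eps$ and the data, which is bounded in $C^\infty\times\mathcal S$. For pairs and for residuals, $O(\eps^k)$ refers to these topologies. For less regular $a$ we use, at each time,
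\[
[a]_\ell=\sum_{2i+j\le3}\ell^{2i+j}\|\partial_t^i\nabla^ja\|_{L^\infty(\Gamma)},\qquad
\ell_{t_0,L}(t)=\min\{1,(t-t_0+L^2\eps^2)^{1/2}\}.
\]
For $\ell=\ell_{t_0,L}$ and $L\ge1$, one has
\begin{equation}\label{ints}
\int_{t_0}^T\eps\ell^{-2}dt\le C,\qquad\int_{t_0}^T\eps\ell^{-3}dt\le\frac2L+T\eps.
\end{equation}

\begin{lemma}\label{rem}
\begin{itemize}
\item For a bounded pair, $R=O(\eps)$. If two bounded pairs differ by $O(\eps^k)$, their remainders $R$ differ by $O(\eps^{k+1})$.
\item If $w$ is bounded in $\mathcal S$, $\eps\le\ell\le1$ and $[a]_\ell+[\alpha]_\ell\le B$, then
\[
\|R(a+\alpha,w)-R(a,w)\|_\infty\le C_B\,\eps\ell^{-3}[\alpha]_\ell.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Count a time derivative as two space derivatives. The formula for $R$ is a finite sum of terms $\eps^mF\prod_iD_ia$ with $m\ge1$. Each derivative $D_i$ has order between $1$ and $3$, and their total order is at most $m+2$. The factor $F$ is smooth in $(t,y,\zeta,a)$, polynomial in $w$ and its derivatives, and rapidly decreasing in $\zeta$, uniformly in $\eps$. Both statements follow, the second one because $\eps^m\ell^{-m-2}\le\eps\ell^{-3}$.
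\end{proof}

\begin{lemma}\label{stab}
Let $w$ be bounded in $\mathcal S$ and $B,k>0$. There are $C,L_0,\eta_*>0$ with the following property. Let $L\ge L_0$ and let $\eps$ be small. On an interval $[t_0,t_1]$, assume that $[a]_\ell\le B$ with $\ell=\ell_{t_0,L}$, that $|g(t,y)|\le B$, and that $\N(u)=\chi\,g\,q'(z/\eps+a)$. If
\[
\eta:=\|(u-u[a,w])(t_0)\|_\infty+\int_{t_0}^{t_1}\|E(a,w)-gq'\|_\infty\,dt\le\eta_*,
\]
then $\|u-u[a,w]\|_\infty\le C(\eta+\eps^k)$ on $[t_0,t_1]$.
\end{lemma}

\begin{proof}
Take $v_s=u[a+s,w]$ for $|s|\le1$. The pair $(v_s,\partial_sv_s)$ is within $CL^{-2}$ of a value of $(q,q')$. So the first assumption of Lemma~\ref{barrier} holds if $L_0$ is large.

Adding a constant $s$ to $a$ changes \eqref{E} only through $z=\eps(\zeta-a-s)$ in the coefficients. Differentiating in $s$ and using $\ell\ge\eps$, we get
\[
\|E(a+s,w)-E(a,w)\|_\infty\le C(1+\eps\ell^{-2})|s|.
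\]
Shifting $gq'$ by $s$ costs at most $C|s|$. We can therefore take $\rho=\|E(a,w)-gq'\|_\infty+\eps^k$ and $\mu=C(1+\eps\ell^{-2})$. Choose $s(t_0)=0$ and $\sigma(t_0)=\eta$, and conclude with \eqref{gron} and \eqref{ints}.
\end{proof}

\subsection{Expansion of free solutions}

We need an expansion of high order which is uniform over $X_\eps$. We derive it by halving the error repeatedly, in the spirit of improvement of flatness \cite{Sa}.

\begin{proposition}\label{exp}
Let $u$ solve $(S_0)$ with $u_0\in X_\eps(\Gamma_0,K)$. For every $t_0\in(0,T)$ and $k\in\{0,\frac12,1,\dots\}$, there is a bounded pair on $[t_0,T]$ such that
\[
E(a,w)=O(\eps^{k+1}),\qquad\|u-u[a,w]\|_{L^\infty([t_0,T]\times M)}\le C\eps^k.
\]
\end{proposition}

\begin{proof}
For $k=0$, take $(a,w)=(0,0)$. We assume the statement for $k$ on $[t_0,T]$ and prove it for $k+\frac12$ on $[t_1,T]$, for any $t_1\in(t_0,T)$.

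Given $\alpha^0\in C(\Gamma)$, a time $s$ and $L\ge1$, we call \emph{smoothing of $\alpha^0$ at $s$} the solution of $J\alpha=0$ with $\alpha(s-L^2\eps^2)=\alpha^0$. The maximum principle and interior estimates give
\[
[\alpha]_{\ell_{s,L}}\le C_1\|\alpha^0\|_\infty\quad\text{on }[s,T],
\]
with $C_1$ independent of $L$. We say that $\alpha^0$ is \emph{slowly varying of size $\eta$} if $\|\alpha^0\|_\infty\le C\eta$ and if, for every fixed $R_0$, its oscillation on balls of radius $R_0\eps$ is $o(\eta)$. In that case the Gaussian bound for the fundamental solution gives $\|\alpha(s)-\alpha^0\|_\infty=o(\eta)$ for fixed $L$.

\smallskip
\emph{Step 1: a first approximation.} If $k>0$, put $a_0=a$ and $\eta_0=C\eps^k$.

If $k=0$, let $\alpha^0(y)=q^{-1}(u(t_0,y,0))$. By Lemma~\ref{layer}, this function is slowly varying of size $1$, and $u(t_0)=q(z/\eps+\alpha^0)+o(1)$ uniformly in the tube. Let $a_0$ be its smoothing at $t_0$. Then
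\[
\|(u-u[a_0,0])(t_0)\|_\infty\le o(1)+CL^{-2}.
\]
By Lemma~\ref{rem} and \eqref{ints}, $\int\|E(a_0,0)\|_\infty dt\le C(\eps+1/L)$. Lemma~\ref{stab} now gives $\|u-u[a_0,0]\|_\infty\le\eta_0$ on $[t_0,T]$. Here $\eta_0\le1$ is a constant, which can be made as small as we wish by taking $L$ large and then $\eps$ small. The bound on $|a_0|$ does not depend on $\eta_0$.

In both cases, we fix $A$ such that $\|a_0-a\|_\infty+3C_1\eta_0\le A\eps^k$. When $k=0$, we take it independent of $\eta_0$.

\smallskip
\emph{Step 2: halving the error.} Let $s_j=t_0+j\eps$ and $\eta_j=2^{-j}\eta_0$. Suppose that, on $[s_j,T]$,
\begin{equation}\label{ind}
J(a_j-a)=0,\qquad|a_j-a|\le A\eps^k,\qquad|u-u[a_j,w]|\le\eta_j,
\end{equation}
and that $\eta_j\ge C_2\eps^{k+1/2}$, where $C_2\ge1$ will be chosen below. Interior estimates give $[a_j-a]_\ell\le C\eps^k$ for $\ell=\min\{1,\sqrt{t-s_j}\}$. By \eqref{split} and Lemma~\ref{rem},
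\begin{equation}\label{old}
\|E(a_j,w)(t)\|_\infty\le C\eps^{k+1}\min\{1,t-s_j\}^{-3/2}\qquad\text{for }t\ge s_j+\eps/2.
\end{equation}
Hence, on $[s_j+\eps/2,s_{j+1}]$, the function $v=(u-u[a_j,w])/\eta_j$ satisfies
\[
|v|\le1,\qquad\eps^2Pv+W''(u[a_j,w])\,v=O(\eta_j+\eps).
\]
On this interval, $a_j$ oscillates by $O(\eps^{1/2})$ on parabolic cylinders whose size is a fixed multiple of $\eps$.

Rescale $v$ at scale $\eps$ around any points at time $s_{j+1}$, along any sequence with $\eps+\eta_j\to0$. A subsequence converges locally uniformly to a bounded solution on $(-\infty,0]\times\R^n$ of one of two equations. If $|z|/\eps\to\infty$, the equation is $v_t=\Delta v-2v$, and the limit vanishes. Otherwise it is $v_t=\Delta_yv-Hv$, in the variable $\zeta=z/\eps+a_j$. Then
\[
v(t)=e^{S\Delta_y}e^{-SH}v(t-S)\qquad\text{for all }S>0,
\]
so $(1-\Pi)v=0$. The coefficient of $q'$ is a bounded ancient solution of the heat equation, hence a constant.

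Let $\alpha^0(y)$ be the value of $(u-u[a_j,w])(s_{j+1})/q'(0)$ at $z=-\eps a_j$. Then $|\alpha^0|\le\sqrt2\,\eta_j$. The description of the limits shows that $\alpha^0$ is slowly varying of size $\eta_j$ and that
\[
u-u[a_j,w]=\chi\,\alpha^0q'(z/\eps+a_j)+o(\eta_j)\qquad\text{at time }s_{j+1}.
\]
Here $o(\eta_j)/\eta_j\to0$ as $\eps+\eta_j\to0$, uniformly in $j$.

Let $\alpha$ be the smoothing of $\alpha^0$ at $s_{j+1}$, with a parameter $L$ unrelated to that of Step 1. Put $a_{j+1}=a_j+\alpha$. For $\ell=\ell_{s_{j+1},L}$, the quantities $[a_j]_\ell$ and $[\alpha]_\ell/\eta_j$ are bounded independently of $j$ and $L$. Taylor's formula, Lemma~\ref{rem}, \eqref{ints} and \eqref{old} give
\begin{align*}
\|(u-u[a_{j+1},w])(s_{j+1})\|_\infty&\le o(\eta_j)+C\eta_jL^{-2},\\
\int_{s_{j+1}}^T\|E(a_{j+1},w)\|_\infty\,dt&\le C\eps^{k+1/2}+C\eta_j(L^{-1}+\eps).
\end{align*}
By Lemma~\ref{stab}, on $[s_{j+1},T]$,
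\[
|u-u[a_{j+1},w]|\le C(\eta_j/L+\eps^{k+1/2})+o(\eta_j).
\]
We choose $L$ and $C_2$ large, then $\eta_0$ small if $k=0$, and finally $\eps$ small. The right-hand side is then at most $\eta_j/2$. The increments of $a_j$ add up to at most $\sqrt2C_1\sum_j\eta_j\le3C_1\eta_0$. So \eqref{ind} holds at rank $j+1$.

\smallskip
\emph{Step 3: correcting the residual.} The iteration stops after $O(|\log\eps|)$ steps, with $\eta_j<C_2\eps^{k+1/2}$ and $s_j\le(t_0+t_1)/2$. Interior estimates give $a_j-a=O(\eps^k)$ in $C^\infty([t_1,T]\times\Gamma)$. Hence $E(a_j,w)=O(\eps^{k+1})$ there.

Write $E(a_j,w)=eq'+e^\perp$ with $e^\perp$ orthogonal to $q'$. Solve $J\alpha'=-e$ with $\alpha'(t_1)=0$, and $Hw'=-e^\perp$. Both corrections are $O(\eps^{k+1})$. By \eqref{split} and Lemma~\ref{rem}, the pair $(a_j+\alpha',w+w')$ has residual $O(\eps^{k+2})$. It approximates $u$ within $C\eps^{k+1/2}$.
\end{proof}

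\section{Carleman inequality with a degenerate measure}

Let $\mathcal M$ be a closed manifold, with a metric depending smoothly on $t$ in a compact interval. Let $\mathcal O\subset\mathcal M$ be open, and let $\psi\ge0$ be a smooth function on $\mathcal M$ without critical points outside $\mathcal O$. We consider smooth functions $p>0$ and $Q\ge0$ of $(t,x)$ such that
\begin{equation}\label{W}
|p_t|+|\nabla\psi\cdot\nabla p|\le Bp,\qquad|Q_t|+|\nabla\psi\cdot\nabla Q|\le BQ.
\end{equation}
No bound is required on $p$, on $Q$, or on their other derivatives. We set $\Delta_p=p^{-2}\operatorname{div}(p^2\nabla\,\cdot)$. In this section, integrals are taken with respect to $p^2\,d\mathrm{vol}\,dt$ over $(t_0,t_0+\theta)\times\mathcal M$, where $\theta\le1$. The weights are
\[
\phi=e^{\lambda\psi},\qquad\tau=\frac{s}{(t-t_0)(t_0+\theta-t)},\qquad\Phi=\tau\,(\phi-2\max\phi).
\]

\begin{theorem}\label{carl}
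There are $\lambda,s_0,C>0$, depending only on the metrics, $\psi$, $\mathcal O$ and $B$, such that for $s\ge s_0\theta$ and every smooth $v$,
\[
\int e^{2\Phi}\big(\tau^3v^2+\tau|\nabla v|^2+\tau Qv^2\big)\le C\int e^{2\Phi}|v_t+\Delta_pv-Qv|^2+C\int1_{\mathcal O}\,e^{2\Phi}\tau^3v^2.
\]
\end{theorem}

\begin{proof}
For $s\ge s_0\theta$ we have $\tau\ge4s_0$, $|\tau'|\le\tau^2/s_0$ and $|\tau''|\le3\tau^3/s_0^2$. Put $\hat v=e^\Phi v$ and
\[
G=\tau^2|\nabla\phi|^2-\Phi_t-Q,\qquad\nu=\Delta\phi+\lambda^{3/2}\phi,\qquad\varrho=\nu-\Delta_p\phi.
\]
The function $\nu$ does not involve $p$, and \eqref{W} gives $|\varrho-\lambda^{3/2}\phi|\le2B\lambda\phi$. The proof never differentiates $\varrho$. We have
\begin{equation}\label{conj}
P_1\hat v+P_2\hat v=e^\Phi(v_t+\Delta_pv-Qv)-\tau\varrho\hat v,
\end{equation}
where
\[
P_1\hat v=\Delta_p\hat v+G\hat v,\qquad P_2\hat v=\hat v_t-2\tau\nabla\phi\cdot\nabla\hat v-\tau\nu\hat v.
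\]
We compute the product of these two terms.
\begin{itemize}
\item The time derivatives of the metric and of $\log p$ are bounded. Integrating by parts in space and in time, we get
\[
\Big|\int P_1\hat v\;\hat v_t\Big|\le C\int\big(|\nabla\hat v|^2+(|G|+|G_t|)\hat v^2\big)\le C_\lambda\int\big(|\nabla\hat v|^2+Q\hat v^2+s_0^{-1}\tau^3\hat v^2\big).
\]
\item Integrating by parts in space,
\begin{align*}
-2\int\tau P_1\hat v\;\nabla\phi\cdot\nabla\hat v={}&\int\tau\big(2\nabla^2\phi(\nabla\hat v,\nabla\hat v)-\Delta_p\phi\,|\nabla\hat v|^2\big)\\
&+\int\tau(\nabla\phi\cdot\nabla G+G\Delta_p\phi)\hat v^2.
\end{align*}
\item In the same way,
\[
-\int\tau\nu\,\hat v\,P_1\hat v=\int\tau\big(\nu|\nabla\hat v|^2+\hat v\,\nabla\nu\cdot\nabla\hat v-\nu G\hat v^2\big).
\]
\end{itemize}
The last two contributions add up to
\begin{multline*}
\int\tau\big(2\nabla^2\phi+\varrho\,\mathrm{Id}\big)(\nabla\hat v,\nabla\hat v)+\int\tau^3\big(2\nabla^2\phi(\nabla\phi,\nabla\phi)-\varrho|\nabla\phi|^2\big)\hat v^2\\
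+\int\tau(\varrho Q-\nabla\phi\cdot\nabla Q)\hat v^2+\int\tau\Big((\varrho\Phi_t-\tau'|\nabla\phi|^2)\hat v^2+\hat v\,\nabla\nu\cdot\nabla\hat v\Big).
\end{multline*}
Since $\nabla^2\phi=\lambda^2\phi\,d\psi\otimes d\psi+\lambda\phi\nabla^2\psi$, we can fix $\lambda$ so large that
\[
2\nabla^2\phi+\varrho\,\mathrm{Id}\ge\mathrm{Id},\qquad\varrho Q-\nabla\phi\cdot\nabla Q\ge Q
\]
everywhere, and that, outside $\mathcal O$,
\[
2\nabla^2\phi(\nabla\phi,\nabla\phi)-\varrho|\nabla\phi|^2\ge\lambda^2\phi^3|\nabla\psi|^2\big(2\lambda^2|\nabla\psi|^2-C\lambda^{3/2}\big)\ge1.
\]
Let $D=\int(\tau^3\hat v^2+\tau|\nabla\hat v|^2+\tau Q\hat v^2)$. The last integral in the sum above, the product with $\hat v_t$, and $\int\tau^2\varrho^2\hat v^2$ are all bounded by $CD/s_0$. Therefore
\[
\int P_1\hat v\,P_2\hat v\ge(1-C/s_0)D-C\int1_{\mathcal O}\tau^3\hat v^2.
\]
We take the square of \eqref{conj} and choose $s_0$ large. The result follows, since $e^\Phi\nabla v=\nabla\hat v-\tau\hat v\nabla\phi$.
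\end{proof}

\paragraph{Choice of the weight}

Assume $(G)$. After decreasing $r$, we can find a compact interval $I\subset(0,T)$ of length at most $1$, with $t_*$ in its interior, and open sets $O_0\Subset O\subset\Gamma$ and $\omega_0\Subset\omega_1\subset M$, such that $O_0$ meets every component of $\Gamma$ and
\[
\overline O\times[-3r,3r]\subset\omega_0,\qquad\Psi_t(\overline{\omega_1})\subset\omega\quad\text{for }t\in I.
\]

\begin{lemma}\label{weight}
There are smooth functions $\psi_0\ge0$ on $\Gamma$ and $\psi\ge0$ on $M$, without critical points outside $O_0$ and $\omega_0$ respectively, such that $\psi$ does not depend on $z$ for $|z|\le r$.
\end{lemma}

\begin{proof}
As in \cite{FI}, take a nonnegative Morse function on $\Gamma$ and move its critical points into $O_0$ by a diffeomorphism. This gives $\psi_0$.

For $|z|\le3r$, put $\psi=\psi_0(y)+\vartheta(z)$, where $\vartheta=0$ on $[-r,r]$ and $\vartheta'\ne0$ elsewhere. Extend $\psi$ to $M$, and perturb it in $\{|z|>2r\}$ so that it is a Morse function there. It now has finitely many critical points in $M'=M\setminus\{|z|\le r\}$, and the other ones lie in $\omega_0$. Since $M$ is connected, each component of $M'$ contains a collar of the tube around some component of $\Gamma$. It therefore meets $\omega_0$. Move the critical points in $M'$ into $\omega_0$ by a diffeomorphism compactly supported in $M'$, and add a constant.
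\end{proof}

\section{Observability and control}

\subsection{Dissipation and observability}

We first keep the setting of Theorem~\ref{carl}, with norms taken for the measure $p^2d\mathrm{vol}$. The exponential weight in the first item below is Davies' device \cite{Da}. That item uses only the bound on $p_t$ in \eqref{W}.

\begin{proposition}\label{abs}
Let $v$ satisfy
\begin{equation}\label{ineq}
|v_t+\Delta_pv-Qv|\le B\big(|\nabla v|+(1+Q)^{1/2}|v|\big).
\end{equation}
\begin{itemize}
\item If $\xi(x)$ is Lipschitz and $|\nabla\xi|^2\le Q/2$, then $\|e^\xi v(t)\|\le C\|e^\xi v(t')\|$ for $t\le t'$.
\item For $\theta\le1$, one has $\|v(t_0)\|\le e^{C/\theta}\|v\|_{L^2((t_0,t_0+\theta)\times\mathcal O)}$.
\end{itemize}
The constant $C$ depends on $p$ and $Q$ only through $B$.
\end{proposition}

\begin{proof}
Use $2|\nabla\xi||v||\nabla v|\le\frac34|\nabla v|^2+\frac23Qv^2$. What remains of $|\nabla v|^2+Qv^2$ absorbs the right-hand side of \eqref{ineq}, and we obtain
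\[
\frac d{dt}\|e^\xi v\|^2\ge-C\|e^\xi v\|^2.
\]
This proves the first item.

Next, apply Theorem~\ref{carl} with $s=s_1\theta$, where $s_1$ is large enough to absorb the right-hand side of \eqref{ineq}. The weight $e^{2\Phi}\tau^3$ is bounded, and it is at least $e^{-C/\theta}$ on the middle half of the time interval. We conclude with the first item, for $\xi=0$.
\end{proof}

We now reduce $(S')$ to \eqref{ineq} by a ground state substitution. Fix $t_0>0$ and apply Proposition~\ref{exp} to $\bar u$, with $k=2$. Put $\zeta=z/\eps+a$ for $|z|\le r$, and $\zeta=\pm\infty$ elsewhere according to the phase. On $[t_0,T]$ we have $V=\eps^{-2}W''(q(\zeta))+O(1)$. We choose
\[
p=\chi(z)\,q'(\zeta)+\eps^2,\qquad Q=2/p.
\]
For the function $\psi$ of Lemma~\ref{weight},
\[
p_t=\chi q''a_t,\qquad\nabla\psi\cdot\nabla p=\chi q''\langle\nabla\psi,\nabla a\rangle_z.
\]
Thus \eqref{W} holds with $B$ independent of $\eps$. The large normal derivative of $p$ is not seen by $\psi$.

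\begin{lemma}\label{ground}
Let $\mathcal L=\pm\partial_t+Z\cdot\nabla-\Delta+c$ have bounded coefficients, with $\mathcal Lz=O(|z|)$ in the tube. Then
\[
(\mathcal L+V)(\chi q'(\zeta))=O(p^{1/2}),\qquad(\mathcal L+V)\,\eps^2=2+O(p).
\]
\end{lemma}

\begin{proof}
In the tube, $(\mathcal L-c)\zeta=O(1+|\zeta|)$ and $|\nabla\zeta|^2=\eps^{-2}+O(1)$. As $q'''=W''(q)q'$, the terms of order $\eps^{-2}$ cancel, and
\[
|(\mathcal L+V)q'(\zeta)|\le C(1+|\zeta|)\,q'\le C(q')^{1/2}.
\]
Where $\chi\ne1$, the function $q'(\zeta)$ and its derivatives are $O(\eps^\infty)$. In particular $q'\le p$ everywhere, and the first formula follows. The second one comes from $W''(q)=2-3\sqrt2\,q'$.
\end{proof}

The lemma applies to $P$. It gives $(P+V)p\ge2-Cp^{1/2}\ge-C'p$, so $e^{C't}p$ is a supersolution. Since $\eps^2\le p\le2$, the propagator $S(t',t)$ of $P+V$ satisfies
\begin{equation}\label{prop}
\|S(t',t)\|_{L^\infty\to L^\infty}\le C\eps^{-2},\qquad t_0\le t\le t'\le T.
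\end{equation}

The operator of $(S')$ has become $-\partial_t-X\cdot\nabla-\Delta+V$. At $z=0$ we have $X\cdot\nabla z=\Delta z$, because $b=0$. Hence, with $\gamma=-\chi(z)\,z\,(\Delta z)|_{z=0}$, the operator
\begin{equation}\label{L}
\mathcal L=e^{-\gamma}(-\partial_t-X\cdot\nabla-\Delta)\,e^{\gamma}
\end{equation}
also satisfies the assumptions of Lemma~\ref{ground}. Write $\varphi=e^\gamma p\,v$. Then $(S')$ reads
\[
v_t+\Delta_pv-Qv=Z\cdot\nabla v+O(p^{-1/2})\,v,
\]
which implies \eqref{ineq}. The weighted norms of $v$ are uniformly equivalent to the usual $L^2$ norms of $\varphi$. Proposition~\ref{abs} therefore gives
\begin{equation}\label{dissi}
\|\varphi(t)\|_{L^2}\le C\|\varphi(t')\|_{L^2},\qquad t_0\le t\le t'\le T.
\end{equation}
Under $(G)$, for $[t,t+\theta]\subset I\cap[t_0,T]$, it also gives
\begin{equation}\label{obs}
\|\varphi(t)\|_{L^2}\le e^{C/\theta}\|\varphi\|_{L^2((t,t+\theta)\times\omega_0)}.
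\end{equation}

\subsection{Proof of Theorem \ref{lin}}

The first item follows from \eqref{dissi} and \eqref{obs}.

For the second one, let $\Gamma^1$ be the component in question. Take $r$ so small that the tube $|z|\le2r$ around $\Gamma^1$ avoids $\Psi_t^{-1}(\omega)$ for $t\in[t_0,T]$. Let $\chi_1$ be equal to $\chi$ in this tube and to $0$ elsewhere. Consider the nonnegative solution of $(S')$ with $\varphi(T)=e^\gamma\chi_1q'(\zeta)$.

In the tube $|z|\le r$ around $\Gamma^1$, put $\underline p=\chi_1q'-\eps^2$. For the operator \eqref{L}, Lemma~\ref{ground} gives
\[
(\mathcal L+V)\underline p\le-2+Cp^{1/2}\le-1+C'p\le C'\underline p.
\]
Since $\underline p<0$ on the boundary of this tube, the maximum principle yields $e^{-\gamma}\varphi\ge e^{-C'(T-t)}\underline p$. Therefore $\|\varphi(t_0)\|_{L^2}\ge c\,\eps^{1/2}$.

Now let $\xi=(|z|-r)_+/\eps$ in the tube $|z|\le2r$ around $\Gamma^1$, and $\xi=r/\eps$ elsewhere. Where $\nabla\xi\ne0$, we have $|\nabla\xi|^2=\eps^{-2}=Q/2$. The first item of Proposition~\ref{abs} gives
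\[
\|\varphi(t)\|_{L^2(\omega)}\le Ce^{-r/\eps}\|\varphi(T)\|_{L^2}\le C\eps^{1/2}e^{-r/\eps}.
\]
Hence $C_{obs}(\eps)\ge c\,e^{r/\eps}$. \hfill$\square$

\subsection{Regular controls}

From now on we assume $(G)$. We improve the regularity of the controls by a cut-off argument, as in \cite{BGP}.

\begin{lemma}\label{ctrl}
Let $[t_1,t_1+\theta]\subset I$.
\begin{itemize}
\item For $h_1\in L^2(\Gamma)$, there is $g\in C_c^\infty((t_1,t_1+\theta)\times O)$ such that the solution of $Jh=g$, $h(t_1)=h_1$, vanishes near $t_1+\theta$. Moreover, $\|g\|_{C^k}\le e^{C_k/\theta}\|h_1\|_{L^2}$ for every $k$.
\item For $v_1\in L^\infty(M)$, there is $f$ supported in $\omega_1$ such that the solution of $(P+V)v=f$, $v(t_1)=v_1$, vanishes at $t_1+\theta$. Moreover, for an integer $m$ depending only on $n$,
\[
\|f\|_\infty+\|v\|_\infty\le\eps^{-m}e^{C/\theta}\|v_1\|_\infty.
\]
\end{itemize}
\end{lemma}

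\begin{proof}
We start with the second item. Let $v^0$ be the free solution. By duality, \eqref{obs} provides a control supported in $(t_1+\theta/4,t_1+\theta/2)\times\omega_0$, of $L^2$ norm at most $e^{C/\theta}\|v_1\|_{L^2}$, whose solution $v^1$ vanishes for $t\ge t_1+\theta/2$. The dual form of \eqref{dissi} bounds $v^0$ and $v^1$ in $L^\infty_tL^2_x$ by $e^{C/\theta}\|v_1\|_{L^2}$.

Take $\rho\in C_c^\infty(\omega_1)$ equal to $1$ near $\overline{\omega_0}$. Take $\vartheta(t)$ going smoothly from $1$ to $0$ on $[t_1+\theta/4,t_1+\theta/2]$, with $j$-th derivative $O(\theta^{-j})$. The function $v=(1-\rho)v^1+\rho\vartheta v^0$ has the required initial and final values, and
\[
f:=(P+V)v=\rho\vartheta'v^0+[P,\rho](\vartheta v^0-v^1).
\]
This control is supported in $[t_1+\theta/4,t_1+\theta/2]\times\operatorname{supp}\rho$. It involves $v^1$ only in a region where $v^1$ solves the homogeneous equation. On cylinders of radius $c\min\{\eps,\sqrt\theta\}$, the rescaled potential is bounded. The interior estimate of the solution and of its gradient by the $L^2$ norm then bounds $f$, with a loss polynomial in $1/\eps$ and $1/\theta$. The bound on $v$ follows from \eqref{prop}.

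For the first item, apply Proposition~\ref{abs} to the adjoint of $J$, with $\mathcal M=\Gamma$, $p=1$, $Q=0$ and the weight $\psi_0$. Repeat the construction with $O_0\Subset O$, using interior estimates of all orders on cylinders of radius $c\sqrt\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Both items use a sequence of shrinking time intervals, as in \cite{LR,LTT}, together with the following fact:
\begin{equation}\label{newton}
\text{if }0\le x_{j+1}\le e^{Cj^2}x_j^2\text{ for }j\ge1,\quad\text{then}\quad x_j\le(C'x_1)^{2^{j-1}}.
\end{equation}
To see it, take logarithms, divide by $2^j$ and sum. In particular, if $x_1$ is small, then $e^{C''j^2}x_j$ is small for all $j$ and tends to $0$, for any fixed $C''$. This justifies by induction the smallness conditions needed below.

\paragraph{Control of the sharp interface}

We begin with the second item. If $F$ is a defining function of a flow, its forcing is
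\[
|\nabla F|^{-1}\Big(PF+\frac{\nabla^2F(\nabla F,\nabla F)}{|\nabla F|^2}\Big).
\]
For $F=z-h(t,y)$, the bracket equals $-Jh+N(h)$. Here $N$ is a smooth function of $(t,y,h,\nabla h,\nabla^2h)$ which vanishes to second order at $(h,\nabla h,\nabla^2h)=0$. So it suffices to drive to zero the solution of
\[
Jh=N(h)+g,\qquad h(0)=h_0,
\]
with $g$ supported in $I\times O$ and $|h|\le r$.

Fix $\tau_1\in I$ with $\tau_1<t_*$, and take $g=0$ on $[0,\tau_1]$. For small $\delta$, Schauder estimates and the contraction principle give a smooth solution. By interior regularity, $\|h(\tau_1)\|_{C^9}\le C\|h_0\|_{C^3}$.

Split $[\tau_1,t_*)$ into intervals $[\tau_j,\tau_{j+1}]$ whose lengths are proportional to $j^{-2}$. Let $x_j=\|h(\tau_j)\|_{C^{8,1/2}}$. On the $j$-th interval, use the control $g_j$ given by Lemma~\ref{ctrl} for the datum $h(\tau_j)$. Let $h_j$ be the corresponding linear solution, extended by zero up to $T$. Its norm in the parabolic H\"older space of order $8+\frac12$ on $[\tau_j,T]\times\Gamma$ is at most $e^{Cj^2}x_j$.

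If this quantity is small, the contraction principle in that space solves the nonlinear equation, with $\|h-h_j\|\le C\|h_j\|^2$. Since $h_j(\tau_{j+1})=0$, we are in the situation of \eqref{newton}. The resulting function $h$ is smooth for $t<t_*$, and its derivatives of order at most $4$ tend to zero as $t\to t_*$. Extended by zero, it defines an admissible flow, with
\[
\mathcal A(\Sigma)\le C\sum_j\|g_j\|_\infty^2\le C\|h_0\|_{C^3}^2.
\]

We turn to the first item. Fix $t_*<t_1<t_2<t_3$ in $I$. The control acts in three stages.

\paragraph{First stage: following the flow}

In this paragraph we use the original coordinates, and $d$ is the signed distance to $\Sigma_t$. It is of class $C^3$ near the flow. Extend $\beta$ as a constant along the normals, and put $Y=\beta\chi_0(d)\nabla d$, where the cut-off $\chi_0$ equals $1$ near $0$. If the support of $\chi_0$ is small enough, $Y$ is supported in $\omega$. It vanishes for $t\ge t_*$, and it satisfies the assumption of Lemma~\ref{layer}.

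We use the feedback $f=Y\cdot\nabla u$. By \eqref{trap}, $u(t_*)\in X_\eps(\Gamma_{t_*},K')$ for some fixed $K'$.

Let us compute the action. Since $|u|\le1$, the energy estimate gives $\int_0^{\eps^2}\!\int_M|\nabla u|^2\le C$. So the times $t\le\eps^2$ contribute $O(\eps)$. Each of $1\pm u$ solves a linear equation with a potential $O(\eps^{-2})$. For $t\ge\eps^2$, interior estimates at scale $\eps$ and \eqref{trap} thus give
\[
\eps|\nabla u|\le C\big(e^{-|d|/\eps}+\sigma_\eps(t)\big),\qquad\text{with}\quad\eps^{-1}\int_0^T\sigma_\eps^2\,dt=O(\eps).
\]
By the last statement of Lemma~\ref{layer}, for each $t\in(0,T)$ and each point of $\Sigma_t$, the integral of $\eps\,\chi_0^2\,|\nabla d\cdot\nabla u|^2$ along the normal tends to $\int_\R q'^2=2\sqrt2/3$. Dominated convergence yields
\[
\eps\int_0^{t_*}\!\!\int_M f^2\longrightarrow\frac{2\sqrt2}{3}\,\mathcal A(\Sigma).
\]
This holds along any sequence of data, hence uniformly. The remaining controls will be bounded in $L^\infty$, so they do not change the limit.

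\paragraph{Second stage: approaching the target}

Let $k=2m+5$, with $m$ given by Lemma~\ref{ctrl}. We take $f=0$ on $[t_*,t_1]$. Apply Proposition~\ref{exp} to the free solution issued from $u(t_*)$, and to $\bar u$. We obtain bounded pairs $(a,w)$ and $(\bar a,\bar w)$ on $[t_1,T]$, with errors $O(\eps^k)$ and residuals $O(\eps^{k+1})$.

Let $\vartheta(t)$ be smooth, equal to $1$ near $t_1$ and to $0$ near $t_2$. We start from
\[
(\hat a,\hat w)=\vartheta\,(a,w)+(1-\vartheta)(\bar a,\bar w),\qquad g=0,
\]
and we consider
\[
\mathcal D=E(\hat a,\hat w)-\vartheta E(a,w)-(1-\vartheta)E(\bar a,\bar w)-gq'.
\]
This function is $O(1)$, and it is supported in a fixed compact subinterval of $(t_1,t_2)$.

Suppose that $\mathcal D=O(\eps^j)$, with such a support. Write $\mathcal D=eq'+e^\perp$ and solve $Hw'=-e^\perp$. Solve also $J\alpha=-e+g'$ with $\alpha(t_1)=0$. Here $g'$ is the control of Lemma~\ref{ctrl} which brings $\alpha$ back to zero after the support of $e$ and before $t_2$. The three corrections are $O(\eps^j)$, and they are supported in a fixed compact subinterval of $(t_1,t_2)$. Add $(\alpha,w',g')$ to $(\hat a,\hat w,g)$. By \eqref{split}, $\mathcal D$ is replaced by
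\[
R(\hat a+\alpha,\hat w+w')-R(\hat a,\hat w).
\]
This is $O(\eps^{j+1})$ by Lemma~\ref{rem}, and it has the same type of support.

After $k$ steps, $E(\hat a,\hat w)-gq'=O(\eps^k)$, and $g$ is bounded and supported in $O$. The pair $(\hat a,\hat w)$ still equals $(a,w)$ near $t_1$ and $(\bar a,\bar w)$ near $t_2$. On $[t_1,t_2]$ we use the control
\[
f=\chi\,g\,q'(z/\eps+\hat a),
\]
which is bounded and supported in $\omega_0$. Lemma~\ref{stab} gives
\begin{equation}\label{close}
\|u(t_2)-\bar u(t_2)\|_\infty\le C\eps^k.
\end{equation}

\paragraph{Third stage: reaching the target}

Split $[t_2,t_3)$ into intervals $[\tau_j,\tau_{j+1}]$ whose lengths are proportional to $j^{-2}$. Put $\eta_j=\|(u-\bar u)(\tau_j)\|_\infty$. On the $j$-th interval, use the control given by the second item of Lemma~\ref{ctrl} for the datum $(u-\bar u)(\tau_j)$. Let $v$ be the corresponding linear solution, so that
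\[
\|f\|_\infty+\|v\|_\infty\le D_j:=\eps^{-m}e^{Cj^2}\eta_j.
\]
The function $e=u-\bar u-v$ vanishes at $\tau_j$ and solves
\[
(P+V)e=-\eps^{-2}\big(3\bar u(v+e)^2+(v+e)^3\big).
\]
If $\eps^{-4}D_j$ is small, then \eqref{prop} and a continuity argument give
\[
\|e\|_\infty\le C\eps^{-4}D_j^2\le D_j.
\]
Since $v(\tau_{j+1})=0$, the numbers $x_j=\eps^{-2m-4}\eta_j$ satisfy the hypothesis of \eqref{newton}. By \eqref{close}, $x_1\le C\eps$.

For small $\eps$, the construction can therefore be continued indefinitely, with $\sup_jD_j\le C\eps$ and $D_j\to0$. The control is bounded and $u(t_3)=\bar u(t_3)$. Taking $f=0$ on $[t_3,T]$ completes the proof. \hfill$\square$

\section*{Conclusion and open problems}

Theorem~\ref{main} bounds the limit of the minimal action from above by $2\sqrt2/3$ times the infimum of $\mathcal A$ over admissible flows. We have not proved a matching lower bound. It would have to account for the nucleation of new interfaces inside $\omega$, as in \cite{KORV,MR}.

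For a disconnected interface, our results do not cover the case where all the components visit $\omega$, but never at the same time. It would also be interesting to treat interfaces which meet a boundary, layers of higher multiplicity, and flows with singularities.

\appendix
\section{On initial data independent of $\eps$}

Let $u_0\in C^2(M;[-1,1])$ satisfy $\nabla u_0\ne0$ on $\Sigma_0=\{u_0=0\}$, the phases being $\{\pm u_0>0\}$. We check that Theorem~\ref{main} holds for this datum, by the generation argument of \cite{Ch1,AHM}. The same argument applies to $\bar u_0$.

The flow of the equation $\mathcal Y'=-W'(\mathcal Y)$ is
\[
\mathcal Y(\tau,\xi)=\xi e^\tau\big(1+\xi^2(e^{2\tau}-1)\big)^{-1/2}.
\]
It satisfies $\mathcal Y_\xi>0$ and $|\mathcal Y_{\xi\xi}|\le\frac32e^\tau\mathcal Y_\xi$. For $C$ large, the functions
\[
\mathcal Y\big(t/\eps^2,\ u_0\pm C\eps^2e^{t/\eps^2}\big)
\]
are therefore a supersolution and a subsolution of $(S_0)$.

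At $t_\eps=\eps^2|\log\eps|$, the second argument is $u_0\pm C\eps$, and $\mathcal Y(|\log\eps|,\xi)\ge1/2$ for $\xi\ge\eps$. Moreover, $|u_0|\ge c|d|$, and the flow moves by $o(\eps)$ during $[0,t_\eps]$. So the free solution satisfies $u(t_\eps)\in X_\eps(\Sigma_{t_\eps},K)$ for some fixed $K$. It remains to take $f=0$ before $t_\eps$ and to start the first stage at that time.

\end{document}
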